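\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\calF}{\mathcal F}
\newcommand{\calH}{\mathcal H}
\newcommand{\sfC}{\mathsf C}
\newcommand{\sfK}{\mathsf K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\begin{document}

\title[Haar Band Matrices with Growing Width]{Spectral Transition and Critical Eigenvectors of Haar Random Band Matrices with Growing Width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the spectral type of semi-infinite unitary band matrices built from independent Haar blocks, for every sequence of block sizes. Widening the band has the same effect as letting the disorder decay in a one-channel problem. If the width at site $k$ is $\sqrt{ck}$, the spectrum is pure point for $c<1/2$ and singular continuous, of dimension $1-1/(2c)$, for $c>1/2$. For finite matrices we obtain the exact law of an eigenvector. This proves, for these matrices, the scaling law of Casati--Molinari--Izrailev and Fyodorov--Mirlin, including the critical window $W^2\asymp N$.
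\end{abstract}

\maketitle

\section{Introduction}

Given positive integers $W_1,W_2,\dots$, put $W_0=0$ and
\[
\calH=\bigoplus_{j\ge0}H_j,\qquad H_j=H_j^-\oplus H_j^+=\bbC^{W_j}\oplus\bbC^{W_{j+1}} .
\]
Let $S_j$ be independent Haar distributed unitary matrices on $H_j$. Define a unitary operator $U$ on $\calH$ by
\begin{equation}\label{U}
(Ux)_j^-=(S_{j-1}x_{j-1})^+,\qquad (Ux)_j^+=(S_{j+1}x_{j+1})^- .
\end{equation}
We call $H_j$ the $j$th \emph{layer} and $H_{j-1}^+\oplus H_j^-$ the $j$th \emph{bundle}. The matrix $U$ is block tridiagonal. It describes a chain of scatterers in which $S_{j-1}$ and $S_j$ are joined by $W_j$ channels. Setting $W_{L+1}=0$ and keeping the layers $0,\dots,L$ gives the \emph{finite model}, of size $N=2(W_1+\dots+W_L)$. Chains of chaotic scatterers go back to \cite{IWZ}. For constant width, operators of this shape were studied as scattering zippers in \cite{MS,BM}.

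This paper is about the localization transition for band matrices at the threshold itself. For Hermitian matrices of size $N$ and width $W$, Casati, Molinari and Izrailev \cite{CMI} observed that the fraction of sites occupied by an eigenvector is a function of $W^2/N$. Fyodorov and Mirlin \cite{FM1,FM2} derived this nonrigorously from a supersymmetric $\sigma$-model. They also predicted that the mean inverse participation ratio is the sum of its ergodic value and its localized value, for every $W^2/N$.

The two sides of the threshold are now understood. Delocalization for $W\gg N^{1/2}$ was proved by Yau and Yin \cite{YY} and by Erd\H os and Riabov \cite{ER}. Localization for $W\ll N^{1/2}$ was proved by Drogin \cite{Dr}, completing a line of work begun in \cite{Sch}. In the window $W^2\asymp N$ there are results on characteristic polynomials \cite{Sh}. To our knowledge, the eigenvector statistics in this window have not been established for any band matrix ensemble.

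In infinite volume the threshold appears when the width grows along the diagonal. One then expects a change of spectral type when the width at site $k$ is of order $\sqrt k$. Our approach comes from Breuer \cite{Br}, who showed that growth of the off-diagonal entries of a random Jacobi matrix acts like the decay of the potential in the model of Kiselev, Last and Simon \cite{KLS}. At the critical rate this gives a transition from pure point to singular continuous spectrum. The same mechanism occurs in an electric field \cite{FL}. The closest result with a growing geometry is Sadel's transition on antitrees \cite{Sa}, where neighbouring layers are coupled by operators of rank one. In \eqref{U} the rank of the coupling is the parameter that grows.

Let $G_a$ denote a gamma variable of shape $a$, and let $X(q,p)$ denote the ratio $G_q/G_{p+1}$ of two independent such variables. With independent $X_j\sim X(W_{j+1},W_j)$, put
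\[
s_n=\sum_{j=1}^n\frac1{W_j},\qquad Z=\sum_{n\ge1}X_1X_2\cdots X_n .
\]
By Kolmogorov's zero--one law, $Z$ is almost surely finite or almost surely infinite. Our first result is

\begin{theorem}\label{spectral}
With probability one, the spectrum of $U$ is the unit circle and the following holds.
\begin{enumerate}
\item If $s_\infty<\infty$, the spectrum is purely absolutely continuous.
\item If $s_\infty=\infty$, there are two possibilities.
\begin{enumerate}
\item If $Z$ is finite, the spectrum is pure point. The space $\calH$ is spanned by eigenvectors whose squared norm on the $n$th bundle is $W_ne^{-(1+o(1))s_n}$.
\item If $Z$ is infinite, the spectrum is purely singular continuous.
\end{enumerate}
\item Suppose $W_n/n\to c\in(0,\infty)$. If $c<1/2$, then {\rm 2(a)} holds, and the squared norms are $n^{1-1/c+o(1)}$. If $c>1/2$, then {\rm 2(b)} holds, and all spectral measures have exact Hausdorff dimension $1-\frac1{2c}$.
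\end{enumerate}
\end{theorem}

\begin{remark*}
Exact dimension $d$ means that the measure is carried by a set of dimension $d$ and vanishes on sets of smaller dimension.
\end{remark*}

\begin{remark*}
If $W_n\sim cn$, the $k$th basis vector lies in a bundle of width $\sim\sqrt{ck}$. If instead this width grows like $k^a$ with $0\le a<1$, the spectrum is pure point for $a<1/2$ and absolutely continuous for $a>1/2$. The condition $s_\infty<\infty$ says that the classical random walk along the channels is transient.
\end{remark*}

The variables $X_j$ are the ratios of the masses of an eigenvector on consecutive bundles. This is an exact statement in finite volume.

\begin{theorem}\label{law}
The finite model has simple spectrum almost surely. Choose one of its $N$ normalized eigenvectors uniformly, with a uniform phase, and call it $\psi$. Let $p_j$ be its squared norm on the $j$th bundle.
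\begin{enumerate}
\item The vector $(p_1,\dots,p_L)$ is distributed as follows. Choose $J$ with $\bbP(J=j)=2W_j/N$. Given $J$, the ratios
\begin{equation}\label{ratios}
\begin{aligned}
p_{j+1}/p_j&\sim X(W_{j+1},W_j)\quad(J\le j<L),\\
p_{j-1}/p_j&\sim X(W_{j-1},W_j)\quad(1<j\le J)
\end{aligned}
\end{equation}
are independent, and $\sum p_j=1$.
\item Given $(p_j)$, the vectors $\psi_{j-1}^+$ and $\psi_j^-$, $1\le j\le L$, are independent and uniform on spheres of squared radius $p_j/2$.
\end{enumerate}
\end{theorem}

As an application we obtain the scaling law.

\begin{theorem}\label{scaling}
Let $W_1=\dots=W_L=W$, so that $N=2WL$. Uniformly in $L\ge2$,
\begin{equation}\label{IPR}
\bbE\sum_{k=1}^N|\psi(k)|^4=\Big(\frac2N+\frac1{3W^2}\Big)\big(1+O(W^{-1})\big).
\end{equation}
If $W\to\infty$ and $N/(2W^2)\to\tau\in(0,\infty)$, the profile $t\mapsto Lp_{\lceil Lt\rceil}$ converges in law, in the uniform norm on $(0,1]$, to the probability density proportional to
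\[
\exp\big(\sqrt{2\tau}\,\mathcal B(t-t_0)-\tau|t-t_0|\big).
\]
Here $\mathcal B$ is a two-sided Brownian motion and $t_0$ is an independent uniform point of $[0,1]$.
\end{theorem}

Formula \eqref{IPR} is the Fyodorov--Mirlin prediction for the unitary symmetry class. The limiting profile is the one that Rifkind and Vir\'ag \cite{RV} found for critical one-channel Schr\"odinger operators.

\begin{remark*}
The self-adjoint band matrix $U+U^*$ has the same spectral type and dimension as $U$. In the finite model it has, almost surely, the same eigenvectors. Our proofs use Haar invariance throughout. They do not apply to band matrices with independent entries, and they do not give the eigenvalue statistics in the critical window.
\end{remark*}

Theorem \ref{spectral} is proved in Section 2, and the other two theorems in Section 3. As in \cite{Br,KLS}, we fix the energy, show that the logarithm of a Pr\"ufer radius is a martingale plus an explicit drift, and pass to spectral measures by rank one averaging \cite{SW}. The new point is that all channels but one can be eliminated exactly. What remains is the Szeg\H o recursion with coefficients of variance $1/(W_n+1)$. For linear growth these are coefficients of Killip--Nenciu type \cite{KN}, whose spectral theory is in \cite[Section 12.7]{Si}.

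The eliminated channels carry most of the mass of a solution, so the one-channel criteria for point spectrum and for dimension do not apply. Propositions \ref{cascade} and \ref{boundary} replace them. The facts about Haar matrices that we need are collected in the Appendix.

\section{Proof of Theorem \ref{spectral}}

Fix a standard basis vector $e\in H_m$. Let $P$ be the projection onto $e$ and let $Q=1-P$. For $|z|<1$ define
\begin{equation}\label{xg}
x(z)=(1-zQU)^{-1}e,\qquad g(z)=\langle e,zUx(z)\rangle .
\end{equation}
We use the same definition when $U$ is replaced by a contraction. Then $\langle e,x\rangle=1$ and $zUx=ge+Qx$, so that
\begin{equation}\label{flux}
x-zUx=(1-g)e,\qquad 1-|g|^2=\|x\|^2-|z|^2\|Ux\|^2 .
\end{equation}
Thus $g$ maps the disc to itself and $g(0)=0$. If $U$ is unitary and $\mu$ is the spectral measure of $U^*$ and $e$, then
\[
F(z):=\int\frac{\zeta+z}{\zeta-z}\,d\mu(\zeta)=\frac{1+g(z)}{1-g(z)} .
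\]
Values on the circle are always radial limits, taken coordinatewise, and $dz$ denotes normalized arc length.

The absolutely continuous part of $\mu$ has density $\re F$, and the singular part is carried by $\{z:g(z)=1\}$. By \eqref{flux}, $x$ is $(1-zU)^{-1}e$ divided by its $e$-coordinate. So at an atom $z$ of $\mu$ the limit $x(z)$ exists in $\calH$, and it is a multiple of the projection of $e$ onto the eigenspace.

The law of $U$ has two symmetries. The first is $U\mapsto\zeta U$, $|\zeta|=1$, which replaces $g(z)$ by $g(\zeta z)$. Consequently, a property that holds almost surely at almost every $z$ holds almost surely at each fixed $z$. The second is
\[
U\mapsto U_\lambda=U(Q+\lambda P),\qquad|\lambda|=1,
\]
which replaces $g$ by $\lambda g$ and $x$ by $e+\lambda Qx$.

\begin{lemma}\label{averaging}
Let $U$ be any random unitary whose law has these two symmetries. Let $h(U,z)\ge0$ be measurable, with $h(U_\lambda,z)=h(U,z)$ and $h(\zeta U,z)=h(U,\zeta z)$. Then
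\[
\bbE\int h(U,z)\,d\mu(z)=\bbE\,h(U,1).
\]
\end{lemma}

\begin{proof}
The average over $\lambda$ of $(1+\lambda g)/(1-\lambda g)$ is $1$. Hence the average of the measures $\mu_\lambda$ of $U_\lambda$ is $dz$. The left side therefore equals $\bbE\int h(U,z)\,dz$, and the first symmetry finishes the proof.
\end{proof}

We eliminate channels with the following operation. If $V$ is a block matrix on $\bbC^p\oplus\bbC^q$ and $1-V_{22}$ is invertible, put
\[
\sfK(V)=(1-V_{22})^{-1}V_{21},\qquad \sfC(V)=V_{11}+V_{12}\sfK(V).
\]
These are characterized by $V(a\oplus\sfK a)=\sfC a\oplus\sfK a$. We say that $\sfC(V)$ is obtained by \emph{closing} the last $q$ channels. It is unitary if $V$ is.

Let $\calF_n$ be the $\sigma$-algebra generated by $S_0,\dots,S_n$. For $n>m$, let $g_n$ be the function \eqref{xg} with $S_{n+1}$ replaced by $0$. It is rational and $\calF_n$-measurable.

If $S_{n+1}$ is replaced by $\zeta S_{n+1}$, then $g(z)$ becomes a holomorphic function of $\zeta$ in the disc, bounded by $1$. For $|\zeta|=1$ this does not change the law, so
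\[
g_n(z)=\bbE[g(z)\mid\calF_n].
\]
By martingale convergence in the Hardy space $H^2$ and rotation invariance, $g_n(z)\to g(z)$ in $L^2(\bbP)$ at each fixed $z$ on the circle. The role of the Pr\"ufer radius is played by $T_n^{-1/2}$, where
\[
T_n=1-|g_n(z)|^2 .
\]

\begin{proposition}\label{prufer}
Fix $|z|=1$. If $s_\infty<\infty$, then $T_n$ has a positive limit, and $|g(z)|<1$, almost surely. If $s_\infty=\infty$, then $\log T_n=-(1+o(1))s_n$, and $|g(z)|=1$, almost surely.
\end{proposition}

\begin{proof}
By \eqref{flux}, $T_n=\|x_{n+1}(z)\|^2$, where $x$ is computed with $S_{n+1}=0$. The first Taylor coefficient of the rational function $x_{n+1}$ that can be nonzero is a product of blocks of $S_n,\dots,S_m$ applied to $e$. It is almost surely nonzero. So $T_n$ vanishes at finitely many $z$ at most, and $T_n>0$ almost surely at a fixed $z$.

Regard the $e$-coordinate of $x$ and the vector $x_n^+$ as inputs. Regard $\langle e,zUx\rangle$ and $(zS_nx_n)^+$ as outputs. Impose $x=zUx$ on all other coordinates of the layers $0,\dots,n$. This closes some channels of a unitary matrix. The determinant involved is a polynomial in $z$ that equals $1$ at $z=0$, so it is almost surely nonzero.

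We get an $\calF_n$-measurable unitary matrix on $\bbC\oplus\bbC^{W_{n+1}}$ with corner entry $g_n$. It can be written as
\[
(1\oplus u)(\Theta\oplus1)(1\oplus v),\qquad
\Theta=\begin{pmatrix}g_n&\sqrt{T_n}\\ \sqrt{T_n}&-\bar g_n\end{pmatrix},
\]
with $u,v$ unitary on $\bbC^{W_{n+1}}$.

The matrix $(v\oplus1)zS_{n+1}(u\oplus1)$ is Haar and independent of $\calF_n$. When the layer $n+1$ is attached, the identity block in $\Theta\oplus1$ closes $W_{n+1}-1$ of its channels. By Lemma \ref{haar}, the result is a Haar matrix on $\bbC\oplus\bbC^{W_{n+2}}$. Its corner entry $\alpha$ is independent of $\calF_n$, has uniform phase, and satisfies $\bbP(|\alpha|^2>t)=(1-t)^{W_{n+2}}$.

Solving the remaining scalar equation gives $g_{n+1}=(g_n+\alpha)/(1+\bar g_n\alpha)$. Therefore
\[
\log T_{n+1}-\log T_n=\log(1-|\alpha|^2)-\log|1+\bar g_n\alpha|^2 .
\]
The first term on the right is minus an exponential variable of mean $1/W_{n+2}$. The second has conditional mean zero. Its conditional second moment is at most $2\sum_kk^{-2}\bbE|\alpha|^{2k}\le4/W_{n+2}$.

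Thus $\log T_n+s_{n+1}$ is a martingale, and the increment from $n$ to $n+1$ has variance $O(1/W_{n+2})$. It converges if $s_\infty<\infty$. Otherwise it is $o(s_n)$ by the strong law for martingales, since $\sum_jW_j^{-1}s_j^{-2}<\infty$.
\end{proof}

We turn to the size of $x(z)$. For $|z|<1$, prescribe $x_j^-$ and solve $x=zUx$ in the other coordinates of the layers $i\ge j$. This defines the reflection matrix
\[
A_j(z):x_j^-\mapsto(zS_jx_j)^- .
\]
It depends only on $S_i$, $i\ge j$. As in \eqref{flux}, it is a holomorphic contraction, and $A_j(0)=0$. In the same way the layers $i<j$ define $B_j(z):x_{j-1}^+\mapsto(zS_{j-1}x_{j-1})^+$.

Put
\[
V_j=zS_j(1\oplus A_{j+1}),\qquad M=(B_m\oplus A_{m+1})zS_m .
\]
Then $A_j=\sfC(V_j)$, and the vector \eqref{xg} satisfies
\begin{equation}\label{rec}
x_m-Mx_m=(1-g)e,\qquad x_{j+1}^-=\sfK(V_j)x_j^-\quad(j>m).
\end{equation}
There is a mirror recursion for $j<m$. In particular, $g$ is obtained from $M$ by closing all channels except $e$.

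\begin{lemma}\label{inner}
Suppose that the model is finite or that $s_\infty=\infty$. For fixed $|z|=1$, all $A_j(z)$ and $B_j(z)$ are almost surely unitary.
\end{lemma}

\begin{proof}
The $B_j$, and the $A_j$ of the finite model, arise by closing channels of finite unitary matrices. So let $s_\infty=\infty$, and choose $e\in H_m^+$.

Replacing $S_{m+1}$ by $(u\oplus1)S_{m+1}$ replaces $A_{m+1}$ by $uA_{m+1}$. Hence we may write $M=(B_m\oplus uA_{m+1})zS_m$ with an independent Haar matrix $u$. Condition on $B_m$ and $A_{m+1}$, and suppose that $A_{m+1}$ has a singular value $\sigma<1$.

For some choice of $(u,S_m)$, the matrix $M$ is diagonal, with entry $\sigma$ at $e$ and nonpositive entries elsewhere. For this choice $D=\det(1-QMQ)$ is nonzero, and closing the other channels gives $g=\sigma$. The functions $D$ and $|D|^2(1-|g|^2)$ are real analytic in $(u,S_m)$, which ranges over a connected manifold. So they are almost surely nonzero. This contradicts $|g(z)|=1$.
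\end{proof}

\begin{proposition}\label{cascade}
Under the assumptions of Lemma \ref{inner}, fix $|z|=1$ and let $e$ lie in the bundle $J$. Almost surely $x(z)$ exists coordinatewise, and
\[
m_j:=\|x_j^-\|^2=\|x_{j-1}^+\|^2 .
\]
The ratios of consecutive $m_j$ are independent and have the laws \eqref{ratios}. Moreover, $\log m_J$ has finite moments of all orders.
\end{proposition}

\begin{proof}
Since $A_{j+1}$ is unitary, $V_j$ is Haar and independent of $(S_i)_{i>j}$. So the $V_j$, $j>m$, are independent Haar matrices. The same is true of their mirror images, and $M$ is Haar and independent of both families. All inverses in \eqref{rec} exist almost surely, so we may pass to the radial limit.

The vectors $x_m$ and $Mx_m$ have coordinates of the same moduli, since $|g|=1$. Together with the unitarity of the reflection matrices, this shows that the two halves of each bundle carry equal mass.

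By Lemma \ref{haar}(2), the squared moduli of the coordinates of $x_m$ are proportional to independent gamma variables, of shape $2$ at $e$ and shape $1$ elsewhere. This gives the claim on $m_J$. It also gives the law of the ratio between the two bundles that meet $H_m$.

To the right of $H_m$ we have
\[
x_{j+1}^-=\sfK(V_j)\cdots\sfK(V_{m+1})\,\sfC(V_{m+1})^{-1}(Mx_m)^+ .
\]
By Lemma \ref{haar}(1), the matrices $M$, $\sfC(V_{m+1})$, $\sfK(V_{m+1})$, $\sfK(V_{m+2}),\dots$ are independent. By Lemma \ref{haar}(3), each $\sfK(V_j)$ multiplies the squared norm by a fresh copy of $X(W_{j+1},W_j)$. The left side is the same, and it uses independent matrices.
\end{proof}

In terms of the digamma function $\Psi$, the variable $\log X(q,p)$ has mean $\Psi(q)-\Psi(p)-1/p$. Its variance is $\Psi'(q)+\Psi'(p+1)=O(1/q+1/p)$. Summing the means and applying Doob's inequality gives
\begin{equation}\label{mom}
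\begin{gathered}
\bbE\log m_n=\log W_n-s_n+O(1),\\
\bbE\max_{j\le n}|\log m_j-\bbE\log m_j|^2=O(1+s_n).
\end{gathered}
\end{equation}
If $s_\infty=\infty$, the strong law gives
\begin{equation}\label{decay}
m_n=W_ne^{-(1+o(1))s_n}\quad\text{almost surely.}
\end{equation}

For the dimension we need the behaviour of $g$ near the circle.

\begin{proposition}\label{boundary}
Suppose $W_n/n\to c>1/2$ and put $\delta=1/(2c)$. Fix $|z|=1$ and write $z_\eps=(1-\eps)z$. For every $\eta>0$, almost surely:
\begin{enumerate}
\item $1-|g(z_\eps)|^2\ge\eps^{\delta+\eta}$ for all sufficiently small $\eps$;
\item $|g(z_\eps)-g(z)|\le\eps^{\delta-\eta}$ for a sequence of $\eps$ tending to $0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We compare $U$ with the finite model that has $n+1$ bundles and the same $S_0,\dots,S_n$. Let $\Phi_w(A)$ be its value of $g(w)$ when the last scatterer is a contraction $A$ on $\bbC^{W_{n+1}}$. For $|w|<1$ this is holomorphic in $A$. With an independent Haar matrix $V$,
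\[
g_n(w)=\Phi_w(0),\qquad g(w)=\Phi_w\big(A_{n+1}(w)/w\big),\qquad g^{(n)}(w):=\Phi_w(V).
\]
Here $A_{n+1}(w)/w$ is a contraction by Schwarz's lemma.

The function $g^{(n)}$ is a Blaschke product with $O(n^2)$ zeros $w_k$. Let $Y_n=\|x(z)\|^2$ in the finite model. By \eqref{flux},
\[
Y_n=\lim_{r\uparrow1}\frac{1-|g^{(n)}(rz)|^2}{1-r^2}=\sum_k\frac{1-|w_k|^2}{|z-w_k|^2}.
\]
Also $Y_n=2\sum_{j\le n+1}m_j$ and $s_n\sim c^{-1}\log n$. So \eqref{mom} gives numbers $y_n$ with
\begin{equation}\label{Y}
y_n=\big(2-c^{-1}+o(1)\big)\log n,\qquad \bbE(\log Y_n-y_n)^2=O(\log n).
\end{equation}

(1) Fix $0<|w|<1$ and write $A=A_{n+1}(w)/w=u_1\diag(\sigma_i)u_2$, with $u_1,u_2$ unitary. The function
\[
A(\zeta)=u_1\diag\Big(\frac{\zeta+\sigma_i}{1+\sigma_i\zeta}\Big)u_2
\]
equals $A$ at $\zeta=0$ and is unitary for $|\zeta|=1$. Let $u$ be an independent Haar matrix. Then $uA$ has the law of $A$, while $uA(\zeta)$ is Haar for $|\zeta|=1$. Both are independent of $\calF_n$.

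Since $|\Phi_w(uA(\zeta))|^2$ is subharmonic in $\zeta$, we get
\[
\bbE\varphi(|g(w)|^2)\le\bbE\varphi(|g^{(n)}(w)|^2)
\]
for every convex nondecreasing $\varphi$. The choice $\varphi(t)=(1-(1-t)/(2a))_+$ gives
\begin{equation}\label{compare}
\bbP\big(1-|g(w)|^2\le a\big)\le2\,\bbP\big(1-|g^{(n)}(w)|^2\le2a\big).
\end{equation}

Take $\kappa>0$ small and $n=\lfloor\eps^{-1/2+\kappa}\rfloor$. By rotation invariance, the probability that some $w_k$ lies within $\eps$ of $z$ is $O(\eps n^2)=O(\eps^{2\kappa})$. Outside this event $|1-\bar w_kz_\eps|\le2|z-w_k|$ for all $k$, and hence
\[
|g^{(n)}(z_\eps)|^2=\prod_k\Big(1-\frac{(1-|z_\eps|^2)(1-|w_k|^2)}{|1-\bar w_kz_\eps|^2}\Big)\le e^{-\eps Y_n/4}.
\]
By \eqref{Y} and Chebyshev's inequality, $\eps Y_n\ge\eps^{\delta+3\kappa}$ outside an event of probability $O(1/|\log\eps|)$. With \eqref{compare},
\[
\bbP\big(1-|g(z_\eps)|^2\le\eps^{\delta+4\kappa}\big)=O(1/|\log\eps|).
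\]
This is summable along $\eps_k=\exp(-(1+\kappa)^k)$. By the Schwarz--Pick lemma, $1-|g(z_\eps)|^2$ changes by a factor of at most $C\eps_k/\eps_{k+1}=C\eps_k^{-\kappa}$ on $[\eps_{k+1},\eps_k]$. Now (1) follows from the Borel--Cantelli lemma, as $\kappa$ is arbitrary.

(2) Let $\eps=n^{-2}$ and $1-\eps<r<1$. We have $|1-\bar wz|\le2|1-\rho\bar wz|$ for $|w|<1$ and $0\le\rho\le1$. Comparing the Blaschke factors one at a time gives
\[
|g^{(n)}(z_\eps)-g^{(n)}(rz)|\le4\eps Y_n .
\]
The function $\zeta\mapsto\log|\Phi_{z_\eps}(\zeta V)-\Phi_{rz}(\zeta V)|$ is subharmonic. Apply the submean inequality at $\zeta=0$, average over $V$, and let $r\uparrow1$. We obtain
\[
\log|g_n(z_\eps)-g_n(z)|\le\bbE[\log(4\eps Y_n)\mid\calF_n].
\]
By \eqref{Y}, it follows that $|g_n(z_\eps)-g_n(z)|\le n^{-1/c+o(1)}$ in probability. Proposition \ref{prufer} gives $T_n=n^{-1/c+o(1)}$. Therefore $1-|g_n(w)|^2\le n^{-1/c+o(1)}$ in probability, for both $w=z$ and $w=z_\eps$.

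It remains to compare $g$ with $g_n$. For $|w|<1$, let $h(\zeta)$ be the value of $g(w)$ with $S_{n+1}$ replaced by $\zeta S_{n+1}$, and let $b=h(0)=g_n(w)$. Then $h=(b+k)/(1+\bar bk)$, where $k$ maps the disc to itself and $k(0)=0$. So
\[
|h-b|\le\frac{1-|b|^2}{|1+\bar bk|}.
\]
By Littlewood's subordination principle, the mean of $|1+\bar bk|^{-1/2}$ over the circle is at most that of $|1+\bar b\zeta|^{-1/2}$. The latter is bounded uniformly in $b$. Hence
\[
\bbE\big[|g(w)-g_n(w)|^{1/2}\,\big|\,\calF_n\big]\le C\,(1-|g_n(w)|^2)^{1/2}.
\]
By Fatou's lemma this also holds at $w=z$.

Combining the estimates, $|g(z_\eps)-g(z)|\le n^{-1/c+o(1)}=\eps^{\delta+o(1)}$ in probability. This implies (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{spectral}]
Changing finitely many $S_j$ is a finite rank perturbation. So the essential spectrum is almost surely constant. It is nonempty and rotation invariant, and hence it is the whole circle. For the other statements it suffices to treat the measure $\mu$ of each basis vector $e$.

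(1) By Proposition \ref{prufer}, $|g(z)|<1$ almost surely. Since $g$ and $\lambda g$ have the same law,
\[
\bbE\re F(z)=\bbE\int\frac{1-|g(z)|^2}{|1-\lambda g(z)|^2}\,d\lambda=1 .
\]
The absolutely continuous part of the probability measure $\mu$ thus has expected mass $1$. So it is almost surely all of $\mu$.

(2) Now $|g|=1$ almost everywhere. So $\mu$ is singular, and $g(z)=1$ for $\mu$-almost every $z$. The numbers $m_j$ are unchanged under $U\mapsto U_\lambda$. By Lemma \ref{averaging}, their almost sure properties at a fixed $z$ hold almost surely at $\mu$-almost every $z$.

Suppose $Z$ is finite. By Proposition \ref{cascade}, $x(z)\in\calH$ for $\mu$-almost every $z$, and by \eqref{flux} it is an eigenvector. There are countably many eigenvalues, so $\mu$ is pure point. The vectors $x(z)$ at the atoms obey \eqref{decay}, and $e$ lies in their closed span.

Suppose $Z$ is infinite. Then $x(z)\notin\calH$ for $\mu$-almost every $z$, so $\mu$ has no atoms.

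(3) By \eqref{decay}, $m_n=n^{1-1/c+o(1)}$. This is summable for $c<1/2$ and not summable for $c>1/2$.

Let $c>1/2$. The quantities in Proposition \ref{boundary} are also unchanged under $U\mapsto U_\lambda$. So its conclusions hold at $\mu$-almost every $z$, where $g(z)=1$. At such points
\[
\re F(z_\eps)=\frac{1-|g(z_\eps)|^2}{|1-g(z_\eps)|^2}\le\frac4{1-|g(z_\eps)|^2}\le4\eps^{-\delta-\eta}
\]
for all small $\eps$, while $\re F(z_\eps)\ge\eps^{-\delta+3\eta}$ along a sequence. Thus $\limsup_{\eps\to0}\eps^{1-s}\re F(z_\eps)$ is finite for $s<1-\delta$ and infinite for $s>1-\delta$.

We use the standard criterion \cite[Sections 2--3]{DJLS}, \cite[Section 10.8]{Si}. For $0<s<1$, the part of $\mu$ on the set where this $\limsup$ is finite vanishes on sets of zero $s$-dimensional Hausdorff measure. The set where it is infinite has zero $s$-dimensional measure. So $\mu$ has exact dimension $1-\delta$.
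\end{proof}

\section{Proof of Theorems \ref{law} and \ref{scaling}}

\begin{proof}[Proof of Theorem \ref{law}]
The basis vectors are the directed edges of a connected multigraph in which every vertex has equal in-degree and out-degree. This graph has an Euler circuit. So for suitable permutation matrices $S_j$, the matrix $U$ is a cyclic permutation and has simple spectrum. The discriminant of the characteristic polynomial is real analytic in the $S_j$, and hence it is almost surely nonzero.

Let $\psi_1,\dots,\psi_N$ be the eigenvectors, and write $p(x)$ for the normalized bundle masses of a vector $x$. For $h\ge0$, Lemma \ref{averaging} gives
\[
\bbE\sum_k|\langle e,\psi_k\rangle|^2h(p(\psi_k))=\bbE\,h(p(x(1))).
\]
Sum over the $2W_j$ basis vectors of the bundle $j$ and use Proposition \ref{cascade}. This gives
\begin{equation}\label{bias}
\bbE[p_jh(p)]=\frac{2W_j}N\,\bbE[h(p)\mid J=j],
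\end{equation}
where the right side refers to the law described in (1). Summing over $j$ proves (1).

The equation $\zeta\psi=U\psi$ gives $\|\psi_j\|^2=\|\psi_{j-1}^+\|^2+\|\psi_{j+1}^-\|^2$. By induction from $j=0$, $\|\psi_{j-1}^+\|=\|\psi_j^-\|$.

Finally, conjugate $U$ by a direct sum of unitaries on the spaces $H_j^\pm$. This multiplies each $S_j$ on both sides by fixed unitaries, so it preserves the law of $U$. Hence the law of $\psi$ is invariant under all such direct sums, which proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{scaling}]
The variable $\log X(W,W)$ has mean $-1/W$, variance $2/W+O(W^{-2})$, and fourth central moment $O(W^{-2})$. Also $L/W\to\tau$, and $J$ is uniform. The statement about the profile follows from Theorem \ref{law} and Donsker's theorem.

For \eqref{IPR}, put $I=\bbE\sum_jp_j^2$. By Theorem \ref{law}(2),
\begin{equation}\label{IW}
\bbE\sum_k|\psi(k)|^4=\frac I{W+1}.
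\end{equation}
We compute $I$ from the density of $p$.

The density of $X(W,W)$ with respect to $d\log\rho$ is proportional to $\rho^W(1+\rho)^{-2W-1}$. Multiply these densities over the ratios in \eqref{ratios}. The product of the measures $d\log\rho$ is Lebesgue measure on the simplex divided by $p_1\cdots p_L$. So the joint density of $(J,p)$ is proportional to $p_J$ times
\begin{equation}\label{density}
(p_1p_L)^{-W-1}\prod_{j=1}^Lp_j^{2W}\prod_{j=1}^{L-1}(p_j+p_{j+1})^{-2W-1}.
\end{equation}
Summing over $J$ shows that the density of $p$ is proportional to \eqref{density}.

Use the coordinates $t_j=p_1+\dots+p_j$, with $t_0=0$ and $t_L=1$. Every factor in \eqref{density} is a power of a difference of two $t_j$. Move all $t_j$ by the flow of the vector field
\[
f(t)=t(1-t)(1-2t),
\]
which preserves $[0,1]$. The integral of \eqref{density} does not change. Write $f[a,b]=(f(b)-f(a))/(b-a)$. These quotients are bounded, so we may differentiate under the integral. We find that
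\[
\begin{aligned}
&\sum_{j=1}^{L-1}f'(t_j)+2W\sum_{j=1}^Lf[t_{j-1},t_j]-(2W+1)\sum_{j=1}^{L-1}f[t_{j-1},t_{j+1}]\\
&\qquad-(W+1)\big(f[t_0,t_1]+f[t_{L-1},t_L]\big)
\end{aligned}
\]
has mean zero.

Substitute $f[a,b]=\frac12(f'(a)+f'(b))-(b-a)^2$ and $f'(t)=1-6t(1-t)$. The terms containing $f'$ cancel except near the ends, where they leave
\[
-2-3Wp_1(1-p_1)-3Wp_L(1-p_L).
\]
For the remaining terms use $(p_j+p_{j+1})^2=2p_j^2+2p_{j+1}^2-(p_{j+1}-p_j)^2$. Since $\bbE p_j=1/L$ by \eqref{bias}, we arrive at
\begin{equation}\label{ward}
(6W+4)I-\bbE(p_1^2+p_L^2)-(2W+1)\,\bbE\sum_{j=1}^{L-1}(p_{j+1}-p_j)^2=2+\frac{6W}L .
\end{equation}

The second term is at most $I$ in absolute value. To estimate the third, let $W\ge2$ and $\rho=p_{j+1}/p_j$. By \eqref{bias},
\[
\bbE(p_{j+1}-p_j)^2=L^{-1}\bbE[p_j(1-\rho)^2\mid J=j],\qquad
\bbE p_j^2=L^{-1}\bbE[p_j\mid J=j].
\]
Given $J=j$, we have $p_j=(a+\rho b)^{-1}$, where $(a,b)$ is positive and independent of $\rho\sim X(W,W)$. So $(a+b)p_j$ lies between $\min(1,\rho^{-1})$ and $\max(1,\rho^{-1})$. It follows that
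\[
\frac{\bbE(p_{j+1}-p_j)^2}{\bbE p_j^2}\le
\frac{\bbE[(1-\rho)^2\max(1,\rho^{-1})]}{\bbE\min(1,\rho^{-1})}=O(W^{-1}).
\]
Thus \eqref{ward} reads $(6W+O(1))I=2+6W/L$, uniformly in $L$. With \eqref{IW}, this is \eqref{IPR} for large $W$. For bounded $W$ the claim follows from $I\le1$.
\end{proof}

\appendix
\section{Closing Channels of a Haar Unitary Matrix}

The fact that $\sfC(V)$ is Haar is due to Neretin \cite{Ne}. For $p=1$, the variable $1+\|\sfK(V)\|^2$ is a Wigner delay time, whose law is known in scattering theory; see \cite{GMB}. The relation between delay times and eigenvector intensities appears in \cite{OF}. We prove the form that we use.

\begin{lemma}\label{haar}
Let $V$ be Haar on $\bbC^p\oplus\bbC^q$. Then $1-V_{22}$ is almost surely invertible, and:
\begin{enumerate}
\item $\sfC(V)$ is Haar and independent of $\sfK(V)$.
\item If $p=1$, the squared moduli of the coordinates of $x=1\oplus\sfK(V)$ have the law of $(G_2,G_1,\dots,G_1)/G_2$, with independent gamma variables.
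\item For a fixed unit vector $a$, $\|\sfK(V)a\|^2$ has the law of $X(q,p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Invertibility follows from the invariance under $V\mapsto\zeta V$.

(1) Replacing $V$ by $(u\oplus1)V$ leaves $\sfK$ unchanged and replaces $\sfC$ by $u\sfC$.

(2) The vector $x$ is $x(1)$ from \eqref{xg}, with $U=V$ and $e$ the first basis vector. Each eigenvector of $V$ is uniform on the sphere. By Lemma \ref{averaging}, the moduli of the coordinates of $x/\|x\|$ are those of a uniform unit vector $\psi$ under the weight $(q+1)|\psi(1)|^2$. Without the weight, their squares are proportional to independent copies of $G_1$. The weight changes the first of these to $G_2$.

(3) Replacing $V$ by $V(u\oplus1)$ replaces $\sfK$ by $\sfK u$, so the law does not depend on $a$. Close all channels of $V$ except the first, and write the resulting vector as $x=a'\oplus b$, with $a'\in\bbC^p$ and $b\in\bbC^q$.

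Then $b=\sfK(V)a'$. The vector $a'$ is obtained by closing all channels of $\sfC(V)$ except the first. By (1), $a'$ is independent of $\sfK(V)$. So $\|b\|^2/\|a'\|^2$ has the law of $\|\sfK(V)a\|^2$. By (2), it has the law of $G_q/G_{p+1}$.
\end{proof}

\end{document}
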